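\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{subsec}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Or}{{\rm O}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\CH}{{\rm CH}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Rationality of equivariant models]
{Rationality of equivariant models\\ and Noether's problem}
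\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k_0$ be a field of characteristic $0$.
To every quadratic form $q$ of even dimension over $k_0$ we attach an equivariant $k_0$-model
of a homogeneous space of a split semisimple group.
The model has a $k_0$-point, and it becomes rational over an extension of $k_0$
exactly when $q$ becomes hyperbolic.
We also construct, for every $n\ge1$, a finite $2$-group for which Noether's problem
has a positive answer over $k_0$ if and only if $-1$ is a sum of $2^{n-1}$ squares in $k_0$.
In particular, there is a finite group for which the answer over a number field
is positive precisely when the field is totally imaginary.
In all negative cases even retract rationality fails.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Fix a field $k_0$ of characteristic $0$ and an algebraic closure $k$ of $k_0$.
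Let $G_0$ be a connected reductive $k_0$-group, and let $Y$ be a homogeneous space of $G=G_0\times_{k_0}k$.
A {\em $G_0$-equivariant $k_0$-model} of $Y$ is a $G_0$-variety $Y_0$
whose base change to $k$ is identified with the $G$-variety $Y$.
For spherical $Y$, the existence and the classification of such models
were studied by Borovoi \cite{Borovoi} and settled by Borovoi and Gagliardi \cite{BG}.
Once the models are known, one wishes to know which of them are rational varieties.

Recall that a geometrically integral $k_0$-variety $X$ is {\em rational}
if it is birational over $k_0$ to an affine space,
and {\em stably rational} if $X\times\A^m$ is rational for some $m$.
It is {\em retract rational} if the identity map of some dense open subset of $X$
factors through an open subset of an affine space.
We call $X$ {\em $\CH_0$-trivial} if, for a smooth projective variety $X'$ birational to $X$,
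the degree map $\CH_0(X'_L)\to\Z$ is bijective for all fields $L\supset k_0$.
Each of these four properties implies the next one.

If $Y$ is spherical and $G_0$ is split, then every model $Y_0$ is rational.
Indeed, $Y_0$ contains an open orbit of a split solvable group,
and such an orbit is rational by Rosenlicht \cite{Rosenlicht}.
Our first theorem shows that without sphericity, even for a split group and a stabilizer of order $16$,
the rationality of a model can express the hyperbolicity of an arbitrary quadratic form.

\begin{theorem}\label{t:models}
Let $d\ge2$ be even, and let $G_0$ be the product of nine copies of the split group $\SO_{4d}$ over $k_0$.
There is a subgroup $A\simeq(\Z/2)^4$ of $G$ with the following property.
For every quadratic form $q$ of dimension $d$ over $k_0$,
the space $Y=G/A$ has a $G_0$-equivariant $k_0$-model $Y_q$ with a $k_0$-point
such that, for every field $K\supset k_0$, the following are equivalent:
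\begin{enumerate}
\item[\rm(i)] $q_K$ is hyperbolic;
\item[\rm(ii)] $Y_{q,K}$ is rational;
\item[\rm(iii)] $Y_{q,K}$ is retract rational;
\item[\rm(iv)] $Y_{q,K}$ is $\CH_0$-trivial.
\end{enumerate}
\end{theorem}

Here the form $q$ is put into the model by twisting.
Our main result says that the same phenomenon occurs with no twisting at all,
for the spaces $\GL_N/H$ where $H$ is an abstract finite group.
Let $H$ act by translations on indeterminates $x_h$, $h\in H$, and set
\[ k_0(H)=k_0(x_h : h\in H)^H. \]
{\em Noether's problem} asks whether $k_0(H)$ is purely transcendental over $k_0$.

\begin{theorem}\label{t:Noether}
For every $n\ge1$ there is a finite group $H_n$, of nilpotency class $2$ and exponent $4$,
such that for every field $k_0$ of characteristic $0$ the following are equivalent:
\begin{enumerate}
\item[\rm(i)] $-1$ is a sum of $2^{n-1}$ squares in $k_0$;
\item[\rm(ii)] $k_0(H_n)$ is purely transcendental over $k_0$;
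\item[\rm(iii)] $k_0(H_n)$ is retract rational over $k_0$;
\item[\rm(iv)] $k_0(H_n)$ is the function field of a $\CH_0$-trivial $k_0$-variety.
\end{enumerate}
\end{theorem}

The {\em level} of a field is the least number of squares with sum $-1$.
By a theorem of Pfister it is a power of $2$ or infinite.
Thus {\em the answers to Noether's problem over $k_0$ determine the level of $k_0$.}
As $n$ grows, the obstruction lies in cohomology of higher and higher degree.

\begin{theorem}\label{t:degree}
The map
\[ H^i(k_0,\Z/2)\to H^i_\nr(k_0(H_n)/k_0,\Z/2) \]
is bijective for all $i\le n$.
For $i=n+2$ it is bijective if and only if the conditions of Theorem \ref{t:Noether} hold.
\end{theorem}

\begin{corollary}\label{c:number}
The group $H=H_3$ has the following properties.
\begin{enumerate}
\item[\rm(i)] Noether's problem for $H$ has a positive answer over a number field
if and only if the field is totally imaginary.
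\item[\rm(ii)] The answer is positive over $\C$ and over every $p$-adic field, and negative over $\R$.
\item[\rm(iii)] There is no generic polynomial for $H$ over $\Q$.
Nevertheless, for every number field $k_0$ and every finite set $S$ of its places,
the map $H^1(k_0,H)\to\prod_{v\in S}H^1(k_{0,v},H)$ is surjective.
\end{enumerate}
\end{corollary}

\begin{remark}
The first negative answers to Noether's problem, due to Swan \cite{Swan} and Voskresenski\u\i,
concern abelian groups.
For these the answer is governed by the cyclotomic extensions of $k_0$; see Lenstra \cite{Lenstra}.
Over $\C$, negative answers were obtained by Saltman \cite{Saltman} and Bogomolov \cite{Bogomolov}
using the unramified Brauer group, and by Peyre \cite{Peyre2} using unramified cohomology of degree $3$.
Serre \cite[Sections 33 and 34]{Serre} used cohomological invariants
to obtain further negative answers over $\Q$.

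The closest earlier result that we know concerns a group of order $64$
from a family of Demarche \cite[Section 6]{Demarche}.
Its field of invariants over $\R$ has a nonconstant unramified Brauer class
that vanishes over $\C$; see Colliot-Th\'el\`ene \cite{CT-Brauer}.
So an obstruction over $\R$ that disappears over $\C$ was already known.
However, an obstruction of that kind persists over every extension in which $\R$ is algebraically closed.
For $n\ge2$ our groups behave differently:
there are two extensions of $\R$, with $\R$ algebraically closed in both,
over which the answers for $H_n$ are opposite; see Example \ref{ex:levels}.
\end{remark}

\begin{remark}
We construct unramified classes by the method of Colliot-Th\'el\`ene and Ojanguren \cite{CTO},
in the form given to it by Peyre \cite{Peyre1} and Asok \cite{Asok}.
The underlying linear algebra is that of the examples of Saltman and Bogomolov.
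Unramified classes divisible by $(-1)$ have been used for other real varieties;
see, for example, Benoist and Pirutka \cite{BP}.
We add two things.
We multiply the whole construction by a Pfister form defined over the ground field,
so that the variety becomes rational exactly when this form becomes hyperbolic.
We then realize the resulting varieties, up to stable birational equivalence, as homogeneous spaces
and, for sums of squares, as linear quotients by abstract finite groups.
\end{remark}

We do not settle the rationality question for models of {\em spherical} spaces of non-split groups.
Remark \ref{r:spherical} describes a real case that we were unable to decide.

The article is organized as follows.
Section \ref{s:prelim} collects the known results that we use.
In Section \ref{s:quadrics} we study a variety given by nine quadratic equations.
In Section \ref{s:models} we prove Theorem \ref{t:models}.
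In Section \ref{s:groups} we pass from systems of diagonal quadratic equations to finite groups.
In Section \ref{s:Noether} we prove Theorems \ref{t:Noether} and \ref{t:degree} and Corollary \ref{c:number}.

\medskip
\noindent{\em Notation and assumptions.}

All fields have characteristic $0$, and all quadratic forms are nondegenerate.

For a field $F$ we write $H^i(F)=H^i(F,\Z/2)$.
The class of $a\in F^\times$ in $H^1(F)$ is denoted by $(a)$, and we omit the sign of the cup product.

A {\em monomial} in $t_1,\dots,t_r$ is a product $t_1^{m_1}\cdots t_r^{m_r}$ with $m_i\in\Z$.

\section{Pfister forms and unramified cohomology}
\label{s:prelim}

\begin{subsec}\label{ss:Pfister}
We refer to Lam \cite{Lam} for quadratic forms.
An {\em $m$-fold Pfister form} over $F$ is a form
\[ \rho=\pf{a_1,\dots,a_m}=\langle1,-a_1\rangle\otimes\dots\otimes\langle1,-a_m\rangle . \]
It represents $1$, and it is hyperbolic as soon as it is isotropic.
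We set $[\rho]=(a_1)\cdots(a_m)\in H^m(F)$.
This class depends only on the isometry class of $\rho$,
and it vanishes if and only if $\rho$ is hyperbolic; see \cite{Voevodsky}, \cite{OVV}.

A subform $\psi$ of $\rho$ of dimension $>2^{m-1}$ is called a {\em neighbor} of $\rho$.
It is isotropic over an extension of $F$ if and only if $\rho$ is hyperbolic over that extension.
If $\dim\psi\ge3$, we write $F(\psi)$ for the function field of the projective quadric $\psi=0$.
\end{subsec}

\begin{lemma}[\rm well-known]\label{l:free}
Let $t_1,\dots,t_r$ be indeterminates.
The $2^r$ classes $\prod_{i\in I}(t_i)$, where $I\subset\{1,\dots,r\}$,
are linearly independent over $H^*(F)$ in $H^*(F(t_1,\dots,t_r))$.
\end{lemma}

\begin{proof}
Let $r=1$ and suppose that $\xi+\eta\,(t_1)=0$ with $\xi,\eta\in H^*(F)$.
Taking the residue at $t_1=0$ gives $\eta=0$, and specializing at $t_1=1$ gives $\xi=0$.
The general case follows by induction.
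\end{proof}

\begin{theorem}[\rm Orlov, Vishik, and Voevodsky]\label{t:OVV}
Let $\psi$ be a neighbor of an $m$-fold Pfister form $\rho$ over $F$, where $m\ge2$.
The kernel of $H^i(F)\to H^i(F(\psi))$ is generated by $[\rho]$ for $i=m$, and it is zero for $i<m$.
\end{theorem}

\begin{proof}
For $i=m$ this is \cite[Theorem 2.1]{OVV}, combined with the Milnor conjecture \cite{Voevodsky}.
That theorem is stated for one particular neighbor,
but the quadrics of any two neighbors of $\rho$ are stably birational.
Now let $i<m$, and let $\xi$ lie in the kernel.
By the first case over $F(t_1,\dots,t_{m-i})$,
the class $\xi\,(t_1)\cdots(t_{m-i})$ is equal to $0$ or to $[\rho]$.
By Lemma \ref{l:free} we have $\xi=0$.
\end{proof}

\begin{theorem}[\rm Knebusch {\cite[Section 5]{Knebusch}}]\label{t:Knebusch}
Let $q$ be a non-hyperbolic quadratic form of even dimension over $K$.
Then there is a field $L\supset K$ such that $q_L$ is Witt equivalent to $\lambda\pi$,
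where $\lambda\in L^\times$ and $\pi$ is an anisotropic $n$-fold Pfister form over $L$ with $n\ge1$.
\end{theorem}

\begin{subsec}\label{ss:nr}
Let $X$ be a geometrically integral $K$-variety, and let $E=K(X)$.
A class in $H^i(E)$ is {\em unramified} if it comes from the \'etale cohomology
of every discrete valuation ring that contains $K$ and has fraction field $E$.
These classes form a group $H^i_\nr(E/K)$.
The classes coming from $H^i(K)$ are called {\em constant}.
We use the following facts.
\begin{enumerate}
\item[(a)] The group $H^i_\nr(E/K)$ does not change
when $E$ is replaced by a purely transcendental extension of finite type \cite[Proposition 1.2]{CTO}.
\item[(b)] Unramified classes remain unramified after an extension of $K$.
They can be evaluated at smooth $K$-points of $X$,
compatibly with such extensions \cite[Section 4.1]{CT-purity}.
\item[(c)] If $X$ is retract rational, then it is $\CH_0$-trivial \cite[Lemme 1.5]{CTP}.
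If $X$ is $\CH_0$-trivial, then for every field $L\supset K$
all classes in $H^i_\nr(L(X)/L)$ are constant \cite[Theorem 2.11]{Merkurjev}.
\end{enumerate}
\end{subsec}

For a finite-dimensional $K$-vector space $W$ and a field $M\supset K$,
we write $M(W)$ for the field obtained from $M$ by adjoining a basis of $W$ as indeterminates.

\begin{lemma}[\rm well-known; the no-name lemma]\label{l:no-name}
Let a finite group $H$ act faithfully by $K$-automorphisms on a field $M$, and linearly on $W$.
Then $M(W)^H$ is purely transcendental over $M^H$.
\end{lemma}

\begin{proof}
By Galois descent, the $M$-vector space $M\otimes_KW$ has a basis fixed by $H$.
This basis generates $M(W)^H$ over $M^H$.
\end{proof}

\section{A system of nine quadrics}
\label{s:quadrics}

\begin{construction}\label{con:Z}
We denote by $(a_e,b_e)$, $e=1,\dots,9$, the following pairs of monomials in $t_1,t_2,t_3,t_4$,
taken in this order:
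\begin{equation}\label{e:pairs}
\begin{gathered}
(t_1,t_1),\quad (t_2,t_2),\quad (t_3,t_3),\quad (t_4,t_4),\\
(t_1,t_3),\quad (t_1,t_4),\quad (t_2,t_3),\quad (t_2,t_4),\quad (t_1t_3,\,t_2t_4).
\end{gathered}
\end{equation}
Let $\pi$ be an $n$-fold Pfister form over a field $K$, where $n\ge1$.
For each $e$ we take two vectors $X_e$ and $X'_e$ of $2^n$ variables each.
We define the $K$-variety $Z_\pi\subset\G_m^4\times\A^{18\cdot2^n}$ by the equations
\begin{equation}\label{e:Z}
a_e(t)\,\pi(X_e)+b_e(t)\,\pi(X'_e)=1,\qquad e=1,\dots,9.
\end{equation}
The projection $Z_\pi\to\G_m^4$ is smooth,
and its fibers are products of smooth affine quadrics of dimension $\ge3$.
Hence $Z_\pi$ is smooth and geometrically integral.
Since $\pi$ represents $1$, the fiber over $(1,1,1,1)$ has a $K$-point.
\end{construction}

\begin{subsec}\label{ss:tower}
Set $F=K(t_1,t_2,t_3,t_4)$ and $E=K(Z_\pi)$.
Consider the forms over $F$
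\[ \psi_e=\langle1\rangle\perp(-a_e\pi)\perp(-b_e\pi). \]
The form $\psi_e$ has dimension $2^{n+1}+1$ and is a subform of
\[ \pi\otimes\pf{a_e,b_e}=\pi\perp(-a_e\pi)\perp(-b_e\pi)\perp a_eb_e\pi . \]
Thus it is a neighbor of this $(n+2)$-fold Pfister form, whose class is
\[ \theta_e=[\pi](a_e)(b_e)\in H^{n+2}(F). \]
The $e$-th equation \eqref{e:Z} defines a dense open subset of the quadric $\psi_e=0$.
Therefore we have a tower of fields
\[ F=F_0\subset F_1\subset\dots\subset F_9=E,\qquad F_e=F_{e-1}(\psi_e). \]
\end{subsec}

\begin{lemma}\label{l:kernel}
The kernel of $H^{n+2}(F)\to H^{n+2}(E)$ is generated by $\theta_1,\dots,\theta_9$.
\end{lemma}

\begin{proof}
The class $\theta_e$ vanishes over $F_e$.
Conversely, if $\xi\in H^{n+2}(F)$ vanishes over $F_e$,
then by Theorem \ref{t:OVV} one of the classes $\xi$ and $\xi+\theta_e$ vanishes over $F_{e-1}$.
We conclude by descending induction on $e$.
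\end{proof}

We consider the class
\[ \alpha=[\pi](t_1)(t_2)\in H^{n+2}(E). \]

\begin{lemma}\label{l:unramified}
The class $\alpha$ is unramified over $K$.
\end{lemma}

\begin{proof}
Let $V\simeq(\Z/2)^4$ be the group of monomials in $t_1,\dots,t_4$ modulo squares.
Let $B$ be the nondegenerate alternating bilinear form on $V$
for which $\{t_1,t_2\}$ and $\{t_3,t_4\}$ are mutually orthogonal and $B(t_1,t_2)=B(t_3,t_4)=1$.
We claim that in $H^{n+2}(E)$ we have
\begin{equation}\label{e:B}
[\pi](f)(g)=B(f,g)\,\alpha\qquad\text{for all } f,g\in V.
\end{equation}
Both sides are symmetric and bilinear, so it suffices to take $f=t_i$ and $g=t_j$ with $i\le j$.
For $(i,j)=(1,2)$ this is the definition of $\alpha$.
For the first eight pairs in \eqref{e:pairs} both sides are zero, because $\theta_1,\dots,\theta_8$ vanish over $E$.
Finally, expanding $\theta_9$ we obtain over $E$
\[ 0=\theta_9=[\pi](t_1)(t_2)+[\pi](t_3)(t_4), \]
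which is \eqref{e:B} for $(i,j)=(3,4)$.

Now let $O\supset K$ be a discrete valuation ring with fraction field $E$.
Its valuation induces a linear form $V\to\Z/2$, whose kernel has dimension at least $3$.
A totally isotropic subspace for $B$ has dimension at most $2$.
Hence there are monomials $f,g$ of even valuation with $B(f,g)=1$.
Modulo squares in $E$, they are equal to units $f',g'$ of $O$.
By \eqref{e:B} we have $\alpha=[\pi](f')(g')$, and this class comes from $O$.
\end{proof}

\begin{lemma}\label{l:nonconstant}
If $\pi$ is not hyperbolic, then $\alpha$ is not constant.
\end{lemma}

\begin{proof}
Suppose that $\alpha$ is the image of $\gamma\in H^{n+2}(K)$.
By Lemma \ref{l:kernel} there are $\varepsilon_e\in\Z/2$ such that
\[ \gamma+[\pi](t_1)(t_2)+\sum_{e=1}^9\varepsilon_e\theta_e=0\quad\text{in } H^{n+2}(F). \]
We write the left-hand side as an $H^*(K)$-linear combination of the classes of Lemma \ref{l:free},
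using the identity $(t_i)(t_i)=(-1)(t_i)$.
The coefficient of $(t_1)(t_2)$ is $(1+\varepsilon_9)[\pi]$,
and the coefficient of $(t_3)(t_4)$ is $\varepsilon_9[\pi]$.
Both must vanish.
Adding them, we obtain $[\pi]=0$, so $\pi$ is hyperbolic.
\end{proof}

\begin{proposition}\label{p:Z}
If $\pi$ is hyperbolic, then $Z_\pi$ is rational over $K$.
Otherwise, $H^{n+2}_\nr(K(Z_\pi)/K)$ contains a nonconstant class.
\end{proposition}

\begin{proof}
If $\pi$ is hyperbolic, then in suitable coordinates $\pi=x_1x_2+x_3x_4+\cdots$.
For each $e$ we solve the $e$-th equation \eqref{e:Z} for the first coordinate of $X_e$,
which occurs in no other equation.
This shows that $Z_\pi$ is rational.
The second assertion follows from Lemmas \ref{l:unramified} and \ref{l:nonconstant}.
\end{proof}

\section{Equivariant models attached to quadratic forms}
\label{s:models}

\begin{construction}\label{con:Y}
Let $d\ge2$ be even.
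Let $h$ be the hyperbolic form of dimension $4d$ over $k_0$, so that $G_0=\SO(h)^9$.
For a quadratic form $q$ of dimension $d$ over $k_0$ we choose an isometry
\begin{equation}\label{e:blocks}
h\simeq q\perp(-q)\perp(-q)\perp q .
\end{equation}
For $e=1,\dots,9$ we define a homomorphism $\iota_e\colon\{\pm1\}^4\to\SO(h)$
by letting $\sigma\in\{\pm1\}^4$ act on the four summands of \eqref{e:blocks} by the scalars
\[ 1,\quad a_e(\sigma),\quad b_e(\sigma),\quad a_e(\sigma)b_e(\sigma). \]
The homomorphism $(\iota_1,\dots,\iota_9)\colon\{\pm1\}^4\to G_0$ is injective,
because $a_e=t_e$ for $e\le4$.
We denote its image by $A_q$ and set
\[ Y_q=G_0/A_q . \]
This is a homogeneous space of $G_0$ with a $k_0$-point.

Over $k$, any two decompositions of $h$ into an ordered orthogonal sum of four subspaces of dimension $d$
are conjugate under $\Or(h)$.
They are also conjugate under $\SO(h)$, because each of them is preserved by a reflection.
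Thus all the subgroups $A_q$ are conjugate in $G$ to one subgroup $A$.
It follows that each $Y_q$ is a $G_0$-equivariant $k_0$-model of $Y=G/A$.
\end{construction}

\begin{lemma}\label{l:Y-rational}
If $q_K$ is hyperbolic, then $Y_{q,K}$ is rational.
\end{lemma}

\begin{proof}
We choose a hyperbolic basis over $K$ in each summand of \eqref{e:blocks}.
We see that $A_q$ is contained in a split maximal torus $T$ of $G_{0,K}$.
Let $U$ and $U^-$ be the unipotent radicals of two opposite Borel subgroups containing $T$.
The product map $U^-\times U\times T\to G_{0,K}$ is an open embedding that commutes with right translations by $T$.
Hence $Y_{q,K}$ contains $U^-\times U\times(T/A_q)$ as an open subset.
This is the product of an affine space and a split torus.
\end{proof}

\begin{lemma}\label{l:Y-Z}
Let $L\supset k_0$ be a field, and let $\pi$ be an $n$-fold Pfister form over $L$ with $n\ge1$.
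Assume that for every quadratic form $\rho$ over any extension of $L$,
the form $q\otimes\rho$ is hyperbolic if and only if $\pi\otimes\rho$ is hyperbolic.
Then $Y_{q,L}$ and $Z_\pi$ are stably birational over $L$.
\end{lemma}

\begin{proof}
Let $A_q=\{\pm1\}^4$ act on $\G_m^4$ by changing the signs of the coordinates $z_1,\dots,z_4$.
Consider the $L$-variety
\[ X=(G_{0,L}\times\G_m^4)/A_q . \]
By Lemma \ref{l:no-name} it is stably birational to $Y_{q,L}$.

The functions $t_i=z_i^2$ define a morphism $X\to\G_m^4$.
Its generic fiber $P$ is the $G_0$-torsor over $F=L(t_1,\dots,t_4)$
induced from the $A_q$-torsor given by the equations $z_i^2=t_i$.
Thus $P=P_1\times\dots\times P_9$, where $P_e$ is an $\SO(h)$-torsor.
By the definition of $\iota_e$, the twist of $h$ by $P_e$ is
\[ q\perp(-a_eq)\perp(-b_eq)\perp a_eb_eq=q\otimes\pf{a_e,b_e}. \]
Let $F'$ be an extension of $F$.
The map $H^1(F',\SO(h))\to H^1(F',\Or(h))$ has trivial kernel.
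Hence $P$ has an $F'$-point if and only if all nine forms $q\otimes\pf{a_e,b_e}$ are hyperbolic over $F'$.
In this case $P_{F'}\simeq G_{0,F'}$ is rational.

Let $Q$ be the product of the nine quadrics $\psi_e=0$ of Subsection \ref{ss:tower}, so that $F(Q)=L(Z_\pi)$.
It has an $F'$-point if and only if all nine forms $\pi\otimes\pf{a_e,b_e}$ are hyperbolic over $F'$.
In this case $Q_{F'}$ is rational.

By our assumption, $P$ and $Q$ have points over the same extensions of $F$.
It follows that $P$ is rational over $F(Q)$ and $Q$ is rational over $F(P)$.
Thus $F(P\times Q)$ is purely transcendental both over $F(P)=L(X)$ and over $F(Q)=L(Z_\pi)$.
\end{proof}

\begin{subsec}{\em Proof of Theorem \ref{t:models}.}
By Lemma \ref{l:Y-rational}, (i) implies (ii).
Clearly (ii) implies (iii), and by \ref{ss:nr}(c), (iii) implies (iv).

Suppose that $q_K$ is not hyperbolic.
We choose $L$ and $\pi$ as in Theorem \ref{t:Knebusch}.
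Since $q_L$ is Witt equivalent to $\lambda\pi$, the assumption of Lemma \ref{l:Y-Z} is satisfied.
Hence $Y_{q,L}$ is stably birational to $Z_\pi$.
By Proposition \ref{p:Z} and \ref{ss:nr}(a), the group $H^{n+2}_\nr(L(Y_q)/L)$ contains a nonconstant class.
By \ref{ss:nr}(c), the variety $Y_{q,K}$ is not $\CH_0$-trivial.
Thus (iv) implies (i). \qed
\end{subsec}

\begin{example}\label{ex:real}
Let $k_0=\R$, and let $q$ have signature $2^nm$ with $m$ odd.
Since $d$ is even, we have $n\ge1$.
The Witt group of a field has no odd torsion.
Hence Lemma \ref{l:Y-Z} applies with $\pi$ the sum of $2^n$ squares,
and the stable birational type of $Y_q$ depends only on $n$.
By Theorem \ref{t:models}, the variety $Y_q$ is stably rational over $K\supset\R$
exactly when $K$ has level at most $2^{n-1}$.
Every power of $2$ is the level of some extension of $\R$; see Example \ref{ex:levels}.
We conclude that two real models $Y_q$ and $Y_{q'}$ are stably birational
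if and only if the signatures of $q$ and $q'$ have the same $2$-adic valuation.
Signature $0$ gives the rational model.
\end{example}

\section{Diagonal quadratic equations and finite groups}
\label{s:groups}

In this section we show that every system of diagonal quadratic equations with monomial coefficients
is an instance of Noether's problem.
We begin with conics, for which the link with the dihedral group of order $8$ is classical.

\begin{construction}\label{con:H}
Let $D$ be the group of order $8$ of signed permutations of two variables $\xi,\eta$.
Set
\[ u=\xi^2+\eta^2,\qquad v=\xi^2-\eta^2,\qquad w=2\xi\eta ; \]
then $u^2=v^2+w^2$.
The group $D$ fixes $u$, and it multiplies $v$ and $w$ by characters $\chi$ and $\chi'$, respectively.
The homomorphism $(\chi,\chi')\colon D\to\{\pm1\}^2$ is surjective, with kernel the center $\{\pm1\}$.

Let $f_j,g_j$, $j=1,\dots,s$, be monomials in $t_1,\dots,t_r$.
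We assume that no $f_j$ is a square.
We define a finite group
\[ H=\bigl\{(\sigma,\delta_1,\dots,\delta_s)\in\{\pm1\}^r\times D^s\ \big|\
\chi(\delta_j)=f_j(\sigma),\ \chi'(\delta_j)=g_j(\sigma)\text{ for all }j\bigr\}. \]
It is a central extension
\begin{equation}\label{e:central}
1\to\{\pm1\}^s\to H\to\{\pm1\}^r\to1 ,
\end{equation}
and it does not depend on any ground field.
\end{construction}

\begin{lemma}\label{l:conics}
Let $E'$ be the function field over $k_0(t_1,\dots,t_r)$ of the product of the conics
\begin{equation}\label{e:conics}
f_j(t)\,x_j^2+g_j(t)\,y_j^2=1,\qquad j=1,\dots,s.
\end{equation}
Then $k_0(H)$ is $k_0$-isomorphic to a purely transcendental extension of $E'$.
\end{lemma}

\begin{proof}
Let $W$ be the $k_0$-vector space with basis $z_1,\dots,z_r,\xi_1,\eta_1,\dots,\xi_s,\eta_s$.
An element $(\sigma,\delta_1,\dots,\delta_s)\in H$ multiplies $z_i$ by $\sigma_i$
and acts on $\xi_j,\eta_j$ by $\delta_j$.
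This representation is faithful.
We form $u_j,v_j,w_j$ from $\xi_j,\eta_j$ as above.
The elements
\[ t_i=z_i^2,\qquad u_j,\qquad x_j=\frac{v_j}{f_j(z)\,u_j},\qquad y_j=\frac{w_j}{g_j(z)\,u_j} \]
of $k_0(W)$ are $H$-invariant.
They satisfy \eqref{e:conics}, because $v_j^2+w_j^2=u_j^2$.
Let $M$ be the field generated by these elements over $k_0$.

The field $M(z_1,\dots,z_r)$ has degree at most $2^r$ over $M$.
It contains $v_j$ and $w_j$, and hence also
\[ \xi_j^2=(u_j+v_j)/2\qquad\text{and}\qquad \eta_j/\xi_j=w_j/(2\xi_j^2). \]
Therefore $[k_0(W):M]\le2^{r+s}=|H|$, and so $M=k_0(W)^H$.
In particular, $M$ has transcendence degree $2s$ over $k_0(t_1,\dots,t_r)$.
This is the dimension of the product of the conics \eqref{e:conics} with $\A^s$, which is an integral variety.
Hence $(x_j,y_j,u_j)_j$ is its generic point, and $M\simeq E'(u_1,\dots,u_s)$ is purely transcendental over $E'$.

It remains to compare $W$ with the regular representation.
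The subgroup $\{\pm1\}^s$ of \eqref{e:central} fixes the $z_i$,
and it acts on the plane $W_j$ spanned by $\xi_j,\eta_j$ through its $j$-th coordinate.
The characters by which $H$ acts on the $z_i$ are distinct.
Since $f_j$ is not a square, $H$ does not act on $W_j$ by scalars,
so $W_j$ is either irreducible or a sum of two distinct characters.
Thus $W$ is a sum of pairwise non-isomorphic simple $k_0[H]$-modules.
It is therefore a direct summand of the regular representation.
By Lemma \ref{l:no-name}, the field $k_0(H)$ is purely transcendental over $k_0(W)^H=M$.
\end{proof}

Next we replace a diagonal equation by a chain of conics, taking its partial sums as new variables.
This is a birational version of the usual inductive description of the values of a diagonal form.

\begin{lemma}\label{l:chain}
Let $F$ be a field, let $m\ge3$, and let $\mu_1,\dots,\mu_m\in F^\times$.
Let $s_2,\dots,s_{m-1}$ be coordinates on $\G_m^{m-2}$, and set $s_1=\mu_1$ and $s_m=1$.
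Let $C\subset\G_m^{m-2}\times\A^{2m-2}$ be the $F$-variety defined by
\begin{equation}\label{e:chain}
\frac{s_{j-1}}{s_j}\,x_j^2+\frac{\mu_j}{s_j}\,y_j^2=1,\qquad j=2,\dots,m.
\end{equation}
Then $C$ is birational over $F$ to $Q\times\A^{m-2}$, where $Q$ is the affine quadric
\[ \mu_1X_1^2+\dots+\mu_mX_m^2=1. \]
\end{lemma}

\begin{proof}
The variety $C$ is a smooth family of products of $m-1$ conics over a torus of dimension $m-2$.
Hence it is geometrically integral of dimension $2m-3$.
The equations \eqref{e:chain} can be written as
\begin{equation}\label{e:recursion}
s_j=s_{j-1}x_j^2+\mu_jy_j^2 ,
\end{equation}
so $F(C)$ is generated by the $x_j$ and the $y_j$.
Set
\[ X_1=x_2x_3\cdots x_m,\qquad X_j=y_j\,x_{j+1}\cdots x_m\quad\text{for }2\le j\le m. \]
Applying \eqref{e:recursion} repeatedly, we obtain $1=s_m=\sum_{j=1}^m\mu_jX_j^2$.
The functions $X_1,\dots,X_m,x_3,\dots,x_m$ thus define a morphism $C\to Q\times\A^{m-2}$.
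They generate $F(C)$, because $x_2$ and the $y_j$ are recovered from them by division.
Since $Q\times\A^{m-2}$ is integral of dimension $2m-3$, the morphism is birational.
\end{proof}

\begin{theorem}\label{t:dictionary}
Let $Z$ be the closed subvariety of the product of $\G_m^p$ with an affine space defined by
\[ \sum_{i=1}^{m_e}\mu_{e,i}(t)\,X_{e,i}^2=1,\qquad e=1,\dots,N, \]
where $m_e\ge3$, the $X_{e,i}$ are the coordinates of the affine space,
and the $\mu_{e,i}$ are monomials in the coordinates $t_1,\dots,t_p$ of the torus.
Then there is a finite group $H$ of order $2^{\,p+\sum_e(2m_e-3)}$,
a central extension of one elementary abelian $2$-group by another,
such that for every field $k_0$ the field $k_0(H)$ is $k_0$-isomorphic
to a purely transcendental extension of $k_0(Z)$.
\end{theorem}

\begin{proof}
We apply Lemma \ref{l:chain} over $F=k_0(t_1,\dots,t_p)$ to each of the $N$ equations,
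with a separate set of new variables $s_{e,2},\dots,s_{e,m_e-1}$ for each $e$.
We obtain $s=\sum_e(m_e-1)$ conics of the form \eqref{e:conics}.
Their coefficients are monomials in $r=p+\sum_e(m_e-2)$ independent variables, namely the $t_i$ and the new variables.
By Lemma \ref{l:chain}, the function field $E'$ of this system is purely transcendental over $k_0(Z)$.
Since $m_e\ge3$, the first coefficient of each conic \eqref{e:chain}
contains a new variable with exponent $\pm1$, so it is not a square.
Hence Construction \ref{con:H} gives a group $H$ of order $2^{r+s}$,
and the theorem follows from Lemma \ref{l:conics}.
\end{proof}

\section{Noether's problem and the level of the ground field}
\label{s:Noether}

\begin{subsec}\label{ss:Hn}
Let $n\ge1$, and let $\pi=\pf{-1,\dots,-1}$ be the sum of $2^n$ squares.
Then \eqref{e:Z} is a system as in Theorem \ref{t:dictionary}, with $p=4$, $N=9$, and $m_e=2^{n+1}$.
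We denote by $H_n$ the corresponding group.
It has order $2^{36\cdot2^n-23}$.
It surjects onto $D$, because for $j=3$ the two coefficients in \eqref{e:chain} are independent modulo squares.
By \eqref{e:central}, it therefore has class $2$ and exponent $4$.
For every field $k_0$, the field $k_0(H_n)$ is purely transcendental over $k_0(Z_\pi)$.
\end{subsec}

\begin{subsec}{\em Proof of Theorem \ref{t:Noether}.}
The sum of $2^{n-1}+1$ squares is a neighbor of $\pi$.
Hence condition (i) means that $\pi$ is hyperbolic over $k_0$.
If it holds, then $Z_\pi$ is rational by Proposition \ref{p:Z}, and (ii) follows from \ref{ss:Hn}.
Clearly (ii) implies (iii), and by \ref{ss:nr}(c), (iii) implies (iv).

If (i) fails, then by Proposition \ref{p:Z} and \ref{ss:nr}(a) the group
\[ H^{n+2}_\nr(k_0(H_n)/k_0)=H^{n+2}_\nr(k_0(Z_\pi)/k_0) \]
contains the nonconstant class $(-1)^n(t_1)(t_2)$.
By \ref{ss:nr}(c), condition (iv) fails as well. \qed
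\end{subsec}

\begin{subsec}{\em Proof of Theorem \ref{t:degree}.}
By \ref{ss:nr}(a) we may replace $k_0(H_n)$ by $E=k_0(Z_\pi)$.
If $\pi$ is hyperbolic, then $E$ is purely transcendental over $k_0$, and the map is bijective in all degrees.
Assume that $\pi$ is not hyperbolic.
We have just seen that the map is not surjective for $i=n+2$.

Let $i\le n$, and choose $z\in Z_\pi(k_0)$.
Evaluation at $z$ shows that the map is injective.
Let $\beta\in H^i_\nr(E/k_0)$.
After subtracting a constant class, we may assume that $\beta(z)=0$.
Set $K=k_0(\pi)$ if $n\ge2$, and $K=k_0(\sqrt{-1})$ if $n=1$.
Then $Z_\pi$ is rational over $K$.
Hence $\beta$ becomes constant over $K(Z_\pi)$, and since $\beta(z)=0$, it becomes zero.

If $n\ge2$, then $K(Z_\pi)=E(\pi)$, and Theorem \ref{t:OVV} shows that $\beta=0$ or $\beta=[\pi]$.
If $n=1$, then $K(Z_\pi)=E(\sqrt{-1})$, and the same conclusion follows from Kummer theory.
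In all cases $\beta$ is constant. \qed
\end{subsec}

\begin{subsec}{\em Proof of Corollary \ref{c:number}.}
For $n=3$, condition (i) of Theorem \ref{t:Noether} says that the sum of five squares is isotropic.
This is true over $\C$ and over every $p$-adic field, and false over $\R$.
By the Hasse--Minkowski theorem, it is true over a number field
if and only if the field has no real place.
This proves (i) and (ii).

The existence of a generic polynomial for $H$ over $\Q$ would imply
that $\Q(H)$ is retract rational; see \cite[Chapter 5]{JLY}.
Hence there is no such polynomial.

Let $k_0$ be a number field.
We show that $Z_\pi$ satisfies weak approximation.
Suppose that we are given points $P_v\in Z_\pi(k_{0,v})$ for $v$ in a finite set $S$.
Since $Z_\pi(k_0)\ne\varnothing$, we may assume that $S$ contains all archimedean places.
We choose $t\in\G_m^4(k_0)$ close to the images of the $P_v$.
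By the implicit function theorem, the fiber of $Z_\pi$ over $t$ has $k_{0,v}$-points close to $P_v$ for $v\in S$.
It also has $k_{0,v}$-points for $v\notin S$,
because a quadratic form of dimension at least $4$ over a $p$-adic field represents $1$.
This fiber is a product of smooth affine quadrics,
so it satisfies the Hasse principle and weak approximation.
Hence it has a $k_0$-point close to all the $P_v$.

Let $U$ be the open subset of the regular representation of $H$ on which $H$ acts freely.
Weak approximation is a stable birational invariant of smooth varieties, so it holds for $U/H$.
By Hilbert's Theorem 90, every $H$-torsor over $k_{0,v}$ is the fiber of $U\to U/H$ over some $k_{0,v}$-point.
The isomorphism class of this fiber is a locally constant function of the point.
Approximating finitely many such points by one $k_0$-point, we obtain the surjectivity in (iii). \qed
\end{subsec}

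\begin{example}\label{ex:levels}
For $m\ge1$, let $K_m$ be the function field over $\R$ of the quadric
\[ x_0^2+x_1^2+\dots+x_{2^m}^2=0. \]
By a theorem of Pfister, $K_m$ has level $2^m$; see \cite[Chapter XI]{Lam}.
The quadric is geometrically integral, so $\R$ is algebraically closed in $K_m$.
In particular, the absolute Galois groups of all the fields $K_m$ act on the roots of unity
through the same group $\{\pm1\}$.
Nevertheless, by Theorem \ref{t:Noether}, the field $K_m(H_n)$ is purely transcendental over $K_m$ for $m<n$,
and it is not even retract rational for $m\ge n$.
\end{example}

\begin{remark}\label{r:spherical}
Let $S^2$ be the real affine quadric $x_1^2+x_2^2+x_3^2=1$.
It is one of the equivariant real models of the spherical space $\SO_3/\SO_2$ described in \cite{Borovoi}.
Let a subgroup $\Delta\subset\{\pm1\}^N$ act on $(S^2)^N$ by antipodal maps.
Then $(S^2)^N/\Delta$ is a real model of a spherical homogeneous space, equivariant for the compact group $\SO_3^N$.
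By Lemma \ref{l:no-name} it is stably birational to a variety as in Theorem \ref{t:dictionary},
with $m_e=3$ and $\mu_{e,1}=\mu_{e,2}=\mu_{e,3}$.
Thus its stable rationality is also an instance of the stable Noether problem over $\R$.
We do not know whether all these varieties are stably rational.
The method of Section \ref{s:quadrics} does not apply to them,
since it needs equations with two independent monomial coefficients.
\end{remark}

\end{document}
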